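\documentclass[11pt,oneside,reqno]{amsart}
\usepackage[vmargin=3.3cm,a4paper]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,mathtools,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\alph*)}

\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\Var}{Var}
\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclarePairedDelimiter\norm{\lVert}{\rVert}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathrm d}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\one}{\boldsymbol 1}
\newcommand{\cO}{\mathcal O}
\newcommand{\pG}{p_{\mathrm{GFF}}}
\newcommand{\pR}{p_{\mathrm{RI}}}
\newcommand{\pS}{p_c^{\mathrm{site}}}

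\begin{document}

\title[Critical densities in high dimensions]
{Positive correlations lower the percolation threshold of the Gaussian free
field and of random interlacements in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the level sets of the Gaussian free field and the vacant set of
random interlacements on $\Z^d$. We prove that, as $d\to\infty$, their
densities at the critical point are
$\frac1{2d}-\frac{2\log d-\log\log d}{4d^2}+O(d^{-2})$ and
$\frac1{2d}-\frac{\log d}{2d^2}+O(d^{-2})$, respectively. Previously they
were known to be $d^{-1+o(1)}$. It follows that in all sufficiently high
dimensions both models percolate at densities at which Bernoulli percolation
does not. This confirms, in these dimensions, the prediction that their
positive correlations facilitate percolation.
\end{abstract}

\keywords{Gaussian free field; level-set percolation; random interlacements;
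critical density; high dimensions}

\maketitle

\section{Introduction}
\label{sec:intro}

Percolation in the presence of slowly decaying correlations has been studied
since the 1980s, see \cite{LS86,BLM87}. Two models on $\Z^d$, $d\ge3$, have
become the standard examples: the level sets of the Gaussian free field, and
the vacant set of random interlacements. Both have a non-trivial phase
transition \cite{BLM87,RS13,Szn10,SS09}, and the two phases are by now well
understood, see for instance \cite{DGRS23}. Much less is known about where
the transition takes place.

A prediction coming from physics, see \cite{PHSS92,ML06}, is that positive
correlations help: the density of the level set at criticality should be
smaller than the critical probability $\pS$ of Bernoulli site percolation on
the same graph. This has been proved on regular trees
\cite[Corollary~4.5]{Szn16} and on Galton--Watson trees with mean offspring
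in $(1,2]$ \cite{DGP22}. The introduction of \cite{DGP22} records it as a
conjecture for a large class of transient graphs. On $\Z^d$, the positivity
of the critical level \cite{DPR18} shows that the critical density is smaller
than $1/2$, but so is $\pS$ \cite{CR85}. To our knowledge, the prediction has
not been established on $\Z^d$ in any dimension.

In high dimensions, the leading order of the critical parameter was found by
Sznitman \cite{Szn11a,Szn11b} for random interlacements, and by Drewitz and
Rodriguez \cite{DR15} for the free field. In both cases the result amounts to
saying that the critical density is $d^{-1+o(1)}$. On the other hand,
\begin{equation}
  \label{eqn:bernoulli}
  \pS=\frac1{2d}+\frac5{8d^2}+O(d^{-3})
\end{equation}
by \cite{HM22}. A comparison with Bernoulli percolation thus needs the
constant in front of $d^{-1}$ and, as it turns out, the next term as well.

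We determine both. To state the result, let $Q$ be the transition matrix of
the simple random walk on $\Z^d$ and $g(x)=\sum_{k\ge0}Q^k(0,x)$ its Green
function. The Gaussian free field $\varphi$ is the centred Gaussian field
with $E[\varphi(x)\varphi(y)]=g(x-y)$, and its level sets are
$E^{\ge h}=\{x:\varphi(x)\ge h\}$. The vacant sets $\mathcal V^u$, $u>0$, of
random interlacements decrease in $u$, and their laws are determined by
\begin{equation}
  \label{eqn:vacant}
  P(K\subset\mathcal V^u)=e^{-u\capa(K)},\qquad K\subset\Z^d\text{ finite},
\end{equation}
see \cite{Szn10}. We say that a random set \emph{percolates} if the origin
lies in an infinite nearest-neighbour component of it with positive
probability. Let $h_\star$ and $u_\star$ be the suprema of those $h$ and $u$
for which $E^{\ge h}$ and $\mathcal V^u$ percolate, and set
\begin{equation}
  \pG\coloneqq P(\varphi(0)\ge h_\star),\qquad
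  \pR\coloneqq P(0\in\mathcal V^{u_\star}).
\end{equation}

\begin{theorem}
  \label{thm:main}
  As $d\to\infty$,
  \begin{align}
    \label{eqn:mainG}
    \pG&=\frac1{2d}-\frac{2\log d-\log\log d}{4d^2}+O(d^{-2}),\\
    \label{eqn:mainR}
    \pR&=\frac1{2d}-\frac{\log d}{2d^2}+O(d^{-2}).
  \end{align}
  In particular, $\pR<\pG<\frac1{2d}<\pS$ for all sufficiently large $d$.
\end{theorem}

In terms of the critical levels, the proof gives
\begin{equation}
  \label{eqn:levels}
  h_\star^2=2\log 2d-\log(4\pi\log 2d)+o(1),\qquad
  u_\star=\log 2d+\frac{3\log d}{2d}+O(d^{-1}).
\end{equation}
These should be compared with $h_\star^2\sim2\log d$ from \cite{DR15} and
$u_\star\sim\log d$ from \cite{Szn11a,Szn11b}. They also give the size of the
gap in Lupu's inequality $h_\star\le\sqrt{2u_\star}$ \cite{Lup16}. Our
arguments need $d$ to be large, and the prediction remains open in low
dimensions.

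Theorem~\ref{thm:main} follows from a criterion which only involves the
probabilities that finite sets are open. For a random set $\cO\subset\Z^d$
and finite $K,L\subset\Z^d$, write
\begin{equation}
  f(K)\coloneqq P(K\subset\cO),\qquad
  I(K,L)\coloneqq\sum_{x\in K}\sum_{y\in L}g(x-y).
\end{equation}

\begin{assumption}
  \label{ass}
  The law of $\cO$ is invariant under the automorphisms of $\Z^d$, the
  function $f$ is positive, and there is $a\in[0,3\log 2d]$ such that for all
  finite $K,L\subset\Z^d$:
  \begin{enumerate}
    \item $f(K\cup L)f(K\cap L)\ge f(K)f(L)$.
    \item $f(K\cup L)\le f(K)f(L)\,e^{aI(K,L)}$ whenever $K\cap L=\emptyset$.
  \end{enumerate}
\end{assumption}

Let $p\coloneqq f(\{0\})$ be the density of $\cO$, and let
$\tilde p\coloneqq f(\{0,e_1\})/p$ be the probability that a site is open
given that a fixed neighbour of it is.

\begin{theorem}
  \label{thm:criterion}
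  There are absolute constants $C_1$ and $d_0$ such that the following holds
  if $d\ge d_0$ and $\cO$ satisfies Assumption~\ref{ass}.
  \begin{enumerate}
    \item If $2d\,p\,e^{a/2d}\le1-\frac{C_1}{2d}$, then $\cO$ does not
      percolate.
    \item If $2d\,\tilde p\ge1+\frac{C_1}{2d}$, then $\cO$ percolates.
  \end{enumerate}
\end{theorem}

We now describe the proofs. The second term in \eqref{eqn:mainG} has a simple
origin. An open site raises the mean of the field at its neighbours by about
$h/2d$, which multiplies their chance of being open by about $e^{h^2/2d}$.
Since $h_\star^2\sim2\log d$, this gain exceeds the loss of order $1/d$
caused by the short cycles of the lattice. The task is to show that all other
effects of the correlations are smaller.

The tool for this is the idea which Černý \cite{Cer23} used to construct the
giant component of the level sets on expanders, building on a decomposition
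from \cite{DGRS23}. One splits off from the field an independent
i.i.d.~component, so that the level set becomes a Bernoulli percolation once
the remainder is frozen. (A splitting of this type on a three-dimensional
sublattice of $\Z^d$ appears already in \cite{RS13}.) In \cite{Cer23} the
i.i.d.~component is used for sprinkling. Here it is used to control the
derivative of $\log f$ with respect to a covariance. The splitting of
\cite{Cer23} cannot be applied as it stands: its i.i.d.~component has
variance $1/2$, which is the most one can extract at all sites of $\Z^d$
simultaneously, and this leads to Assumption~\ref{ass}(b) with
$a\approx4h^2$. However, each derivative involves only two sites, and at two
sites one can extract all of the variance up to $O(1/d)$. In
Section~\ref{sec:decomposition} we obtain in this way $a=h^2+3$, which
matches the gain described above. For random interlacements,
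Assumption~\ref{ass} follows from classical properties of the capacity.

Theorem~\ref{thm:criterion}(a) is proved in Section~\ref{sec:subcritical}. A
first moment bound over all long paths does not work, because paths which
fill a large ball are too likely to be open. We instead use the first moment
for paths with $(2d)^3$ sites, and pass to larger scales with a binary tree
of well separated paths, similarly to \cite{Rat15}.

For Theorem~\ref{thm:criterion}(b), the usual approach in high dimensions
would be to grow large components by a branching process and to merge them by
sprinkling, cf.~\cite{ABS04,DR15}. This does not seem to reach the required
precision, as the branching number exceeds one only by about $\log d/d$. We
use a second moment computation over random paths, in the tradition of
\cite{CD83,Kes90,BPP98}. The paths must be self-avoiding and sparse, and yet
have $2d-O(1)$ choices for almost every step. They are constructed in
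Section~\ref{sec:paths}, and the second moment is bounded in
Section~\ref{sec:supercritical}. Section~\ref{sec:proof} concludes.

\section{Preliminaries}
\label{sec:prelim}

This section fixes the notation and collects the estimates on the Green
function. Throughout,
\begin{equation}
  n\coloneqq2d .
\end{equation}
We write $\abs x$ and $\norm x$ for the $\ell^1$- and $\ell^\infty$-norms of
$x\in\Z^d$, and $\abs K$ for the cardinality of a set $K$. Distances are
$\ell^1$-distances unless stated otherwise. Note that at most $n^k$ sites
satisfy $\abs x=k$. The constants $c,C$ are positive and absolute, and may
change from line to line; $C_k$ may depend on $k$. We always assume that $d$
is larger than a suitable absolute constant. For finite $K$ we set
\begin{equation}
  I(K)\coloneqq\frac12\sum_{x,y\in K,\,x\ne y}g(x-y).
\end{equation}

Let $Z$ be a standard normal variable, $\bar\Phi(t)=P(Z\ge t)$, and let
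$\Lambda=-\bar\Phi'/\bar\Phi$ be its hazard rate. Since
$\Lambda(t)=E[Z\mid Z\ge t]$ and
$\Lambda(t)^2\le E[Z^2\mid Z\ge t]=1+t\Lambda(t)$,
\begin{equation}
  \label{eqn:hazard}
  \Lambda\text{ is positive and increasing},\qquad
  \Lambda(t)\ge t,\qquad \Lambda(t)^2\le t^2+2 .
\end{equation}

Estimates of the following kind are well known. We include a proof because we
need them uniformly in $d$.

\begin{lemma}
  \label{lem:green}
  Let $k\ge1$. For all $d$ large enough (depending on $k$) and $x\in\Z^d$,
  \begin{align}
    \label{eqn:gdecay}
    g(x)&\le C_k\,n^{-(\abs x\wedge k)}(1+\norm x)^{-6},\\
    \label{eqn:gone}
    g(0)-1=g(e_1)&=n^{-1}+O(n^{-2}),\\
    \label{eqn:gtail}
    \textstyle\sum_{j\ge2k}Q^j(0,x)&\le C_k\,n^{-k}.
  \end{align}
\end{lemma}

\begin{proof}
  Let $q_s(j)=e^{-s}\sum_{l\ge0}(s/2)^{2l+\abs j}/(l!\,(l+\abs j)!)$ be the
  heat kernel of the rate one walk on $\Z$. Then
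  $g(x)=d\int_0^\infty\prod_iq_s(x_i)\,\D s$. The kernel decreases in
  $\abs j$, satisfies $q_s(j)\le s^{\abs j}q_s(0)$, and
  $q_s(0)\le(1+cs)^{-1/2}$. Hence, if $\abs x\ge l$ and $0\le l\le2k$,
  \begin{equation}
    \label{eqn:gaux}
    g(x)\le d\int_0^\infty s^l(1+cs)^{-d/2}\,\D s\le C_kn^{-l}.
  \end{equation}
  This proves \eqref{eqn:gdecay} for $\abs x\le2k$. By Markov's inequality
  for the twelfth moment, $q_s(j)\le C(s+s^6)j^{-12}$ for $j\neq0$. Using
  this for the largest coordinate of $x\ne0$ gives
  $g(x)\le C\norm x^{-12}$. The geometric mean of this bound and of
  \eqref{eqn:gaux} with $l=2k$ proves \eqref{eqn:gdecay} for $\abs x>2k$.

  Next, $g(0)=1+g(e_1)$, and $g(e_1)$ is the average of $g$ over the
  neighbours of $e_1$, which is $g(0)/n+O(n^{-2})$ by \eqref{eqn:gdecay}.
  This yields \eqref{eqn:gone}.

  Finally, the steps of a closed walk can be grouped into pairs of opposite
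  steps, so
  \begin{equation}
    \label{eqn:return}
    Q^{2k}(0,y)\le Q^{2k}(0,0)\le(2k-1)!!\,n^{-k}.
  \end{equation}
  The sum in \eqref{eqn:gtail} equals $\sum_yQ^{2k}(0,y)g(x-y)$, and is thus
  at most $C_kn^{-k}\sum_{\abs z<k}g(z)+\sup_{\abs z\ge k}g(z)\le C_kn^{-k}$.
\end{proof}

\begin{lemma}
  \label{lem:energy}
  If $\abs K\le n^3$, then $I(K)\le Cn^{-1/4}\abs K$.
\end{lemma}

\begin{proof}
  We have $2I(K)\le\sum_{j\ge1}\langle\one_K,Q^j\one_K\rangle$. By
  \eqref{eqn:gtail} with $k=6$, the terms with $j\ge12$ add up to at most
  $Cn^{-6}\abs K^2\le Cn^{-3}\abs K$. In particular, this bounds the term
  $j=12$. Jensen's inequality for the spectral measure of $\one_K$ then gives
  $\langle\one_K,Q^j\one_K\rangle\le(Cn^{-3})^{j/12}\abs K$ for
  $1\le j\le11$.
\end{proof}

\section{Decomposition of the field}
\label{sec:decomposition}

In this section we verify Assumption~\ref{ass} for the level sets, with a
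value of $a$ which is optimal up to an additive constant. Let
$G=(g(x-y))_{x,y\in\Z^d}$, let $G_K$ be its restriction to $K\times K$, and
let $\Pi_x$ be the matrix whose only non-zero entry is a $1$ at $(x,x)$. We
write $A\succeq B$ if $A-B$ is positive semi-definite. The first lemma says
that independent noise of variance almost $g(0)$ can be split off at any two
sites.

\begin{lemma}
  \label{lem:split}
  Let $\sigma^2\coloneqq n/(n+1)$. Then $G\succeq\sigma^2(\Pi_x+\Pi_y)$ for
  all $x\ne y$.
\end{lemma}

\begin{proof}
  By the domain Markov property, $\varphi$ is the sum of two independent
  fields, one of which vanishes outside $\{x,y\}$ and has covariance
  $(\Id-Q_{\{x,y\}})^{-1}$ on $\{x,y\}$. The eigenvalues of this
  $2\times2$ matrix are at least $(1+1/n)^{-1}$.
\end{proof}

We will use three classical facts about a centred Gaussian vector with
covariance matrix $\Sigma$ and, if it is non-degenerate, density
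$\rho_\Sigma$.
\begin{itemize}
  \item Plackett's identity \cite{Pla54}: for $x\neq y$, the derivative of
    $\rho_\Sigma$ in the variable $\Sigma_{xy}=\Sigma_{yx}$ equals
    $\partial_x\partial_y\rho_\Sigma$.
  \item Pitt's theorem \cite{Pit82}: if all entries of $\Sigma$ are
    non-negative, then any two square integrable increasing functions of the
    vector are non-negatively correlated.
  \item If the off-diagonal entries of $\Sigma^{-1}$ are non-positive, then
    $\rho_\Sigma(v)\rho_\Sigma(w)\le
    \rho_\Sigma(v\vee w)\rho_\Sigma(v\wedge w)$. Moreover, non-negative
    functions with $f_1(v)f_2(w)\le f_3(v\vee w)f_4(v\wedge w)$ satisfy
    $\int f_1\int f_2\le\int f_3\int f_4$, see \cite{KR80}.
\end{itemize}
Multiplicative comparison inequalities based on Plackett's identity were
obtained, for the opposite tail, in \cite{LS02}.

\begin{proposition}
  \label{pro:gff}
  Let $h>0$ and $h^2\le\frac52\log n$. Then $\cO=E^{\ge h}$ satisfies
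  Assumption~\ref{ass} with $a=h^2+3$, and
  \begin{equation}
    \label{eqn:pairG}
    \tilde p\ge p\,e^{(h^2-1)/n}.
  \end{equation}
\end{proposition}

\begin{proof}
  We begin with Assumption~\ref{ass}(b). Let $K,L$ be disjoint. For
  $s\in[0,1]$, let $\varphi^s$ be the centred Gaussian vector on $K\cup L$
  with the non-degenerate covariance
  \begin{equation}
    G^s\coloneqq s\,G_{K\cup L}+(1-s)(G_K\oplus G_L).
  \end{equation}
  Set $F(s)=P(\varphi^s\ge h\text{ on }K\cup L)$. Then $F(0)=f(K)f(L)$ and
  $F(1)=f(K\cup L)$. By Plackett's identity,
  \begin{equation}
    \label{eqn:plackett}
    F'(s)=\sum_{x\in K}\sum_{y\in L}g(x-y)\,F_{xy}(s),
  \end{equation}
  where $F_{xy}(s)$ is the derivative $\partial_{h_x}\partial_{h_y}$ of
  $P(\varphi^s(z)\ge h_z\text{ for all }z)$ at $h_z\equiv h$.

  Fix $x\in K$ and $y\in L$. Lemma~\ref{lem:split} implies
  $G_K\succeq\sigma^2\Pi_x$ and $G_L\succeq\sigma^2\Pi_y$, and thus
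  $G^s\succeq\sigma^2(\Pi_x+\Pi_y)$. We can therefore write
  \begin{equation}
    \label{eqn:decomposition}
    \varphi^s=\psi+\sigma Z_x\one_{\{x\}}+\sigma Z_y\one_{\{y\}},
  \end{equation}
  where $Z_x,Z_y$ are independent standard normal variables, and $\psi$ is an
  independent centred Gaussian vector. All covariances of $\psi$ are
  non-negative, and by \eqref{eqn:gone},
  $\Var\psi(x)=\Var\psi(y)=g(0)-\sigma^2\le C/n$. Put
  $\tau_z=(h-\psi(z))/\sigma$. Conditioning on $\psi$ gives $F(s)=E[A]$ and
  $F_{xy}(s)=E[AB]$, where
  \begin{equation}
    A=\bar\Phi(\tau_x)\bar\Phi(\tau_y)\prod_{z\ne x,y}\one_{\{\psi(z)\ge h\}},
    \qquad
    B=\sigma^{-2}\Lambda(\tau_x)\Lambda(\tau_y).
  \end{equation}
  As a function of $\psi$, $A$ is increasing and $B$ is decreasing. By Pitt's
  theorem, $F_{xy}(s)\le F(s)E[B]$. By the Cauchy--Schwarz inequality and
  \eqref{eqn:hazard},
  \begin{equation}
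    E[B]\le\sigma^{-2}\big(E[\tau_x^2]+2\big)
    \le\sigma^{-4}(h^2+C/n)+2\sigma^{-2}\le h^2+3 .
  \end{equation}
  Inserting this into \eqref{eqn:plackett} yields
  $(\log F)'\le(h^2+3)I(K,L)$, and Assumption~\ref{ass}(b) follows by
  integration.

  For Assumption~\ref{ass}(a), recall that $\Id-G_{K\cup L}^{-1}$ is the
  sub-stochastic transition matrix of the successive visits of the walk to
  $K\cup L$. Hence the third of the above facts applies to the density $\rho$
  of $\varphi$ on $K\cup L$. We take for $f_1,\dots,f_4$ the function $\rho$
  multiplied by the indicator that the field is at least $h$ on $K$, on $L$,
  on $K\cup L$ and on $K\cap L$, respectively.

  It remains to show \eqref{eqn:pairG}. Let $r=g(e_1)/g(0)$ and
  $b=h/\sqrt{g(0)}$, so that $p=\bar\Phi(b)$. Given $\varphi(0)\ge h$ and its
  value, $\varphi(e_1)$ is normal with mean at least $rh$ and variance
  $g(0)(1-r^2)$. Thus $\tilde p\ge\bar\Phi(b')$ with
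  $b'=b\sqrt{(1-r)/(1+r)}$. By \eqref{eqn:hazard} and \eqref{eqn:gone},
  \[
    \log\frac{\tilde p}p\ge\int_{b'}^b\Lambda(t)\,\D t
    \ge\frac{b^2-b'^2}2=\frac{b^2r}{1+r}
    =\frac{h^2}n+O\Big(\frac{h^2}{n^2}\Big).\qedhere
  \]
\end{proof}

The analogous statement for random interlacements is simpler, due to the
explicit formula \eqref{eqn:vacant}. Recall that $\capa(K)$ is the total mass
of the equilibrium measure $e_K$. This measure is supported on $K$, and
satisfies $0\le e_K\le1$ and $Ge_K=1$ on $K$.

\begin{proposition}
  \label{pro:ri}
  Let $0<u\le\frac54\log n$. Then $\cO=\mathcal V^u$ satisfies
  Assumption~\ref{ass} with $a=2u$, and $\tilde p\ge p\,e^{(2u-1)/n}$.
\end{proposition}

\begin{proof}
  Assumption~\ref{ass}(a) is the strong subadditivity of the capacity. For
  disjoint $K,L$, let $\nu=e_K+e_L$. Expanding
  $\langle\nu-e_{K\cup L},G(\nu-e_{K\cup L})\rangle\ge0$ gives
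  \[
    \capa(K\cup L)\ge2\nu(K\cup L)-\langle\nu,G\nu\rangle
    \ge\capa(K)+\capa(L)-2I(K,L),
  \]
  which is Assumption~\ref{ass}(b). Finally, $\capa(\{0\})=1/g(0)$ and
  $\capa(\{0,e_1\})=2/(g(0)+g(e_1))$. By \eqref{eqn:gone}, this gives
  $\log(\tilde p/p)=2u/n+O(u/n^2)$.
\end{proof}

\section{Absence of percolation}
\label{sec:subcritical}

We now prove Theorem~\ref{thm:criterion}(a). Adding one site at a time,
Assumption~\ref{ass}(b) gives
\begin{equation}
  \label{eqn:upperf}
  f(K)\le p^{\abs K}e^{aI(K)}.
\end{equation}
Let $M\coloneqq n^3$, and let $\mathcal W$ be the set of self-avoiding paths
with $M$ sites starting at the origin. We identify paths with their ranges in
the notation. The next lemma shows that, on average over $\mathcal W$, only
consecutive sites of a path interact.

\begin{lemma}
  \label{lem:firstmoment}
  For $0\le a\le3\log n$,
  $\sum_{\gamma\in\mathcal W}e^{aI(\gamma)}\le\big(ne^{(a+C)/n}\big)^M$.
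\end{lemma}

\begin{proof}
  Let $X_1=0,X_2,\dots,X_M$ be a simple random walk. The sum equals
  $n^{M-1}E[e^{aI(X)};X\in\mathcal W]$. Call a pair of times $s<t$
  \emph{exceptional} if $\abs{X_t-X_s}<(t-s)\wedge5$. By
  Lemma~\ref{lem:green}, the pairs which are not exceptional contribute to
  $I(X)$ at most
  \begin{equation}
    M\big(g(e_1)+Cn^{-2}+CMn^{-5}\big)\le M(n^{-1}+Cn^{-2}).
  \end{equation}
  Let $\chi_t$ be the indicator that $t$ is the larger element of some
  exceptional pair, and $R=\sum_t\chi_t$. Define $R'$ in the same way, using
  the smaller elements. The exceptional pairs involve at most $R+R'$ sites.
  By Lemma~\ref{lem:energy}, on $\{X\in\mathcal W\}$ they contribute to
  $aI(X)$ at most $Can^{-1/4}(R+R')\le(R+R')/2$. By time reversal, $R$ and
  $R'$ have the same law. In view of the Cauchy--Schwarz inequality, it
  therefore suffices to show that
  \begin{equation}
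    \label{eqn:expR}
    E[e^R]\le e^{CM/n}.
  \end{equation}

  If $\chi_t=1$, then either two of the last $20$ steps before $t$ are
  opposite, or $X_t$ is within distance $4$ of $\{X_s:s\le t-20\}$. Given
  $(X_s)_{s\le t-20}$, the first event has probability at most $C/n$. By
  \eqref{eqn:return}, the second one has probability at most
  $CMn^4n^{-10}$. Hence $E[\chi_t\mid X_s,s\le t-20]\le C/n$. We split the
  times into residue classes modulo $20$, apply Hölder's inequality, and
  condition successively within each class. This gives
  $E[e^R]\le(1+e^{20}C/n)^M$, proving \eqref{eqn:expR}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}(a)]
  Let $L_k=6^kM$. We define families $\mathcal T_k(x)$ of subsets of $\Z^d$
  recursively. $\mathcal T_0(x)$ consists of the sets $x+\gamma$ with
  $\gamma\in\mathcal W$. For $k\ge1$, $\mathcal T_k(x)$ consists of the sets
  $K\cup K'$ with
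  \begin{equation}
    K\in\mathcal T_{k-1}(x),\qquad K'\in\mathcal T_{k-1}(x'),\qquad
    \norm{x'-x}=3L_{k-1}.
  \end{equation}
  By induction, every set in $\mathcal T_k(x)$ has $2^kM$ elements and lies
  within $\ell^\infty$-distance $L_k$ of $x$, and its two halves $K,K'$ are
  at $\ell^\infty$-distance at least $L_{k-1}$ from each other.

  An infinite component of $\cO$ which contains $x$ also contains a site $x'$
  with $\norm{x'-x}=3L_{k-1}$. By induction again, it contains a set from
  $\mathcal T_k(x)$ for every $k$. The probability that the origin is in an
  infinite component is thus at most
  $Z_k\coloneqq\sum_{K\in\mathcal T_k(0)}f(K)$.

  By \eqref{eqn:gdecay}, the two halves satisfy
  $aI(K,K')\le Ca(2^{k-1}M)^2L_{k-1}^{-6}\le1$. Assumption~\ref{ass}(b) and
  translation invariance then imply
  \begin{equation}
    Z_k\le e\,(L_k+1)^dZ_{k-1}^2\le e^{Ckn\log n}Z_{k-1}^2 .
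  \end{equation}
  Since $\sum_kk2^{-k}<\infty$, it follows that
  $2^{-k}\log Z_k\le\log Z_0+Cn\log n$. If $C_1$ is large enough, then
  \eqref{eqn:upperf}, Lemma~\ref{lem:firstmoment} and the hypothesis of the
  theorem give
  \[
    Z_0\le\big(npe^{(a+C)/n}\big)^M\le e^{-M/n}=e^{-n^2}.
  \]
  Consequently, $Z_k\to0$ as $k\to\infty$.
\end{proof}

\section{A measure on thin paths}
\label{sec:paths}

Here we construct the random path used in the second moment computation, and
estimate how much time it spends close to a fixed realisation of itself. The
numerical constants below are chosen for convenience.

Let $m\coloneqq n^2$. A \emph{block} is a path
$\omega=(\omega_0,\dots,\omega_{m-1})$ with $\omega_0=0$ and steps in
$\{\pm e_6,\dots,\pm e_d\}$, such that any $100$ consecutive steps are
parallel to distinct axes. In particular,
$\abs{\omega_t-\omega_s}=t-s$ if $0\le t-s\le100$. Let $\nu_0$ be the uniform
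distribution on blocks. Under $\nu_0$, given the past, each step is uniform
on a set of at least $n-210$ directions, and it never reverses the preceding
step. The displacement over $k\le100$ steps determines these steps up to
their order. Hence, for all $y$ and $0\le t<t+k<m$,
\begin{equation}
  \label{eqn:spread}
  \nu_0(\omega_{t+k}=y\mid\omega_0,\dots,\omega_t)\le Cn^{-(k\wedge100)}.
\end{equation}
A block is \emph{thin} if $\abs{\omega_t-\omega_s}\ge50$ whenever $t-s>100$.
By \eqref{eqn:spread}, a block fails to be thin with probability at most
$Cm^2n^{49}n^{-100}$. The law $\nu\coloneqq\nu_0(\,\cdot\mid\text{thin})$
therefore satisfies
\begin{equation}
  \label{eqn:density}
  \nu\le(1+n^{-2})\,\nu_0 .
\end{equation}

Let $(\omega^j)_{j\ge0}$ be independent with law $\nu$, and let
$(\xi_j)_{j\ge0}$ be independent of them, i.i.d., and uniform on
$\{e_1,\dots,e_5\}$. We define an infinite path $\Gamma$ by $\Gamma_0=0$ and
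\begin{equation}
  \Gamma_{jm+s}=\Gamma_{jm}+\omega^j_s\quad(0\le s<m),\qquad
  \Gamma_{(j+1)m}=\Gamma_{jm+m-1}+\xi_j .
\end{equation}
The times $jm,\dots,jm+m-1$, and the sites visited at these times, are said
to belong to block $j$. Call $x_1+\dots+x_5$ the \emph{height} of $x$. Block
$j$ has height $j$, so $\Gamma$ is self-avoiding.

For the rest of this section, $\gamma$ is a fixed possible realisation of
$\Gamma$, and
\begin{equation}
  U(y)\coloneqq\sum_{x\in\gamma}g(x-y),\qquad y\in\Z^d.
\end{equation}
All bounds are uniform in $\gamma$.

\begin{lemma}
  \label{lem:thin}
  \begin{enumerate}
    \item Two sites in the same block of $\gamma$ are neighbours only if they
      are consecutive. For any $y$, at most $C$ sites of $\gamma$ are at
      distance less than $25$ from $y$.
    \item $U\le C$. Moreover, $U(y)\le C/n$ if $y\notin\gamma$, and
      $U(y)\le Cn^{-18}$ if $y$ is at distance at least $20$ from $\gamma$.
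  \end{enumerate}
\end{lemma}

\begin{proof}
  The first claim in (a) follows from the definition of a thin block. Two
  sites of one block which are both at distance less than $25$ from $y$ are
  at most $100$ steps apart, and at most $49$ blocks contain such a site.
  This proves the second claim.

  If the heights of $x$ and $y$ differ by $i$, then $\norm{x-y}\ge i/5$. By
  \eqref{eqn:gdecay} with $k=20$, the sites of $\gamma$ at distance at least
  $20$ from $y$ contribute to $U(y)$ at most
  $Cmn^{-20}\sum_{i\ge0}(1+i/5)^{-6}\le Cn^{-18}$. By (a), there are at most
  $C$ other sites. Each of them contributes at most $C/n$, unless it is $y$
  itself.
\end{proof}

The conditioning in the definition of $\nu$ destroys the step-by-step
description of a block. We will thus replace $\nu$ by $\nu_0$ in those blocks
in which we need to stop the path. A \emph{history at time $t$} is a path
$z=(z_0,\dots,z_t)$ which is the beginning of a concatenation, as above, of
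blocks that need not be thin. For $t'>t$, let $P_z^{t'}$ be the law of
$(\Gamma_0,\dots,\Gamma_{t'})$ when the path starts with $z$, and is
continued using $\nu_0$ in the blocks containing $t$ and $t'$, and using
$\nu$ in the blocks strictly between them. We write $E_z^{t'}$ for the
corresponding expectation.

\begin{lemma}
  \label{lem:visits}
  For every history $z$ at time $t$:
  \begin{enumerate}
    \item $P_z^{t'}(\Gamma_{t'}\in\gamma)\le Cn^{-2}$ if $t'\ge t+2$ is in
      the same block as $t$.
    \item $\sum_{t'>t+100}E_z^{t'}[U(\Gamma_{t'})]\le Cn^{-6}$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  (a) If $t'-t<25$, then at most $C$ sites of $\gamma$ can be reached, by
  Lemma~\ref{lem:thin}(a). By \eqref{eqn:spread}, each has probability at
  most $Cn^{-2}$. If $t'-t\ge25$, then each of the $m$ sites of $\gamma$ at
  the right height has probability at most $Cn^{-25}$.

  (b) Let $t'=jm+s>t+100$ with $0\le s<m$. We claim that
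  \begin{equation}
    \label{eqn:point}
    \max_yP_z^{t'}(\Gamma_{t'}=y)\le Cn^{-50}.
  \end{equation}
  If $s\ge50$, apply \eqref{eqn:spread} to the last $50$ steps before $t'$.
  If $s<50$, apply it to the last $50$ steps within block $j-1$. These are
  made after time $t$, and the later steps are independent of them. If block
  $j-1$ does not contain $t$, we also use \eqref{eqn:density}. This proves
  \eqref{eqn:point}.

  At most $Cmn^{19}$ sites of height $j$ are at distance less than $20$ from
  $\gamma$. By \eqref{eqn:point} and Lemma~\ref{lem:thin}(b),
  $E_z^{t'}[U(\Gamma_{t'})]\le Cn^{-18}$. The times $t'$ which are at most
  $n^{10}$ blocks after $t$ thus contribute at most
  $Cmn^{10}n^{-18}=Cn^{-6}$.

  Suppose now that $t'$ is $i>n^{10}$ blocks after $t$. Let $\pi$ be the
  projection on the first five coordinates, and let $v_l\in\Z^5$ be the
  projection of block $l$ of $\gamma$. By \eqref{eqn:gdecay},
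  \begin{equation}
    U(\Gamma_{t'})\le Cm\sum_{l\ge0}(1+\norm{\pi\Gamma_{t'}-v_l})^{-6}.
  \end{equation}
  The vector $\pi\Gamma_{t'}-\pi z_t$ is multinomial with $i$ trials and five
  equally likely outcomes, so it takes each value with probability at most
  $Ci^{-2}$. As $v$ ranges over the points of $\Z^5$ of height $j$ and $l$
  over the blocks, the differences $v-v_l$ are distinct. Since
  $\sum_{v\in\Z^5}(1+\norm v)^{-6}<\infty$, we obtain
  $E_z^{t'}[U(\Gamma_{t'})]\le Cmi^{-2}$. These times contribute at most
  $Cm^2n^{-10}=Cn^{-6}$.
\end{proof}

\section{Existence of an infinite component}
\label{sec:supercritical}

We prove Theorem~\ref{thm:criterion}(b) in two steps. We first bound an
exponential functional of $\Gamma$, and then show that it dominates the
relevant second moment. Let $\gamma$ and $U$ be as in the last section, and
let $0\le a\le3\log n$. For $\varepsilon\in(0,1]$ define
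\begin{equation}
  V(y)\coloneqq
  \begin{cases}
    n/(1+\varepsilon),&\text{if }y\in\gamma,\\
    2aU(y),&\text{if }y\notin\gamma.
  \end{cases}
\end{equation}
By Lemma~\ref{lem:thin}(b), and since $U\ge1$ on $\gamma$,
\begin{equation}
  \label{eqn:Vbounds}
  V\le n\text{ and }V\le nU\text{ everywhere},\qquad
  V\le Ca/n\text{ outside }\gamma .
\end{equation}

\begin{proposition}
  \label{pro:functional}
  If $C_1$ is large enough and $C_1/n\le\varepsilon\le1$, then, uniformly in
  $\gamma$,
  \begin{equation}
    E\Big[\prod_{t\ge1}\big(1+V(\Gamma_t)\big)\Big]\le\frac C\varepsilon .
  \end{equation}
\end{proposition}

\begin{proof}
  We expand the product, as in the proof of Khas'minskii's lemma
  \cite{Kha59}. The expectation equals
  \begin{equation}
    \label{eqn:expansion}
    \sum_{r\ge0}\ \sum_{0<t_1<\dots<t_r}E\Big[\prod_{i=1}^rV(\Gamma_{t_i})\Big].
  \end{equation}
  In each term we replace $\nu$ by $\nu_0$ in the blocks containing one of
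  $0,t_1,\dots,t_r$. By \eqref{eqn:density}, this costs a factor of at most
  $(1+n^{-2})^{r+1}$.

  The steps $\xi_j$ have only five possible values, and need to be
  compensated for. To this end we introduce the weight
  \begin{equation}
    \theta(jm+s)\coloneqq n^{3s/m},\qquad j\ge0,\ 0\le s<m,
  \end{equation}
  which grows slowly within each block and drops at its end. For a
  non-negative function $F$ on histories, and a history $z$ at time $t$, set
  \begin{equation}
    \label{eqn:operator}
    \mathsf TF(z)\coloneqq(1+n^{-2})\sum_{t'>t}\frac{\theta(t')}{\theta(t)}\,
    E_z^{t'}\big[V(\Gamma_{t'})F(\Gamma_0,\dots,\Gamma_{t'})\big].
  \end{equation}
  In $\mathsf T^r$ the ratios of the weights telescope, and
  $\theta\ge1=\theta(0)$. Hence \eqref{eqn:expansion} is at most
  $2\sum_{r\ge0}\mathsf T^r1(z^0)$, where $z^0$ is the history at time $0$.

  We write $\mathsf T=\mathsf T_0+\mathsf T_1+\mathsf T_2$, where
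  \begin{itemize}
    \item $\mathsf T_0$ is the part of \eqref{eqn:operator} where $t'=t+1$ is
      in the same block as $t$, and $\Gamma_{t'}\in\gamma$;
    \item $\mathsf T_1$ is the part where $t'\le t+100$ is in the same block
      as $t$, and $\Gamma_{t'}\notin\gamma$;
    \item $\mathsf T_2$ is the rest.
  \end{itemize}
  The following bounds hold uniformly over all histories.

  The term $\mathsf T_0^k1$ counts the ways to make $k$ steps to sites of
  $\gamma$, within one block and without backtracking. All these sites have
  the same height, so they lie in one block of $\gamma$. By
  Lemma~\ref{lem:thin}(a), there are at most $C$ choices for the first site
  and two for the direction, after which the steps are determined. Each step
  carries a factor of at most
  \[
    (1+n^{-2})\,n^{3/m}\,\frac{n}{(1+\varepsilon)(n-210)}
    \le\Big(1+\frac{300}n\Big)\Big(1-\frac\varepsilon2\Big)
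    \le1-\frac\varepsilon4,
  \]
  provided that $C_1\ge1200$. Hence
  $\mathsf R\coloneqq\sum_{k\ge0}\mathsf T_0^k$ satisfies
  \begin{equation}
    \label{eqn:R}
    \mathsf R1\le C/\varepsilon .
  \end{equation}

  If $t<t'\le t+101$, then $\theta(t')/\theta(t)\le2$. Thus, by
  \eqref{eqn:Vbounds} and Lemma~\ref{lem:visits}(a),
  \begin{equation}
    \label{eqn:Tone}
    \mathsf T_11\le\frac{Ca}n,\qquad
    \mathsf T_1\mathsf T_01\le\frac{Ca}n\cdot n\cdot\frac C{n^2}
    \le\frac{Ca}{n^2}.
  \end{equation}
  In the second bound we used that the site of $\gamma$ is visited at one of
  the times $t+2,\dots,t+101$, within the block of $t$.

  The operator $\mathsf T_2$ contains three kinds of terms. In the first,
  $t+2\le t'\le t+100$ is in the block of $t$ and $\Gamma_{t'}\in\gamma$.
  These contribute at most $Cn\cdot n^{-2}$ to $\mathsf T_21$, by
  Lemma~\ref{lem:visits}(a). In the second, $t'\le t+100$ is in the next
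  block. Then $\theta(t')/\theta(t)\le2n^{-3}$, and the contribution is at
  most $Cn^{-2}$. In the third, $t'>t+100$. Using $\theta\le n^3$, $V\le nU$
  and Lemma~\ref{lem:visits}(b), the contribution is at most
  $Cn^3\cdot n\cdot n^{-6}$. Together,
  \begin{equation}
    \label{eqn:Ttwo}
    \mathsf T_21\le C/n .
  \end{equation}

  Let $\mathsf S=\mathsf T_1+\mathsf T_2$. Since
  $\mathsf R1=1+\mathsf T_0\mathsf R1$, the estimates
  \eqref{eqn:R}--\eqref{eqn:Ttwo} imply
  \begin{equation}
    \mathsf S\mathsf R1
    \le\mathsf T_11+\frac C\varepsilon
    \big(\mathsf T_1\mathsf T_01+\mathsf T_21\big)
    \le\frac{Ca}n+\frac C{n\varepsilon}\le\frac12,
  \end{equation}
  if $C_1$ and $d$ are large enough. Therefore
  $\sum_r\mathsf T^r1=\sum_{j\ge0}\mathsf R(\mathsf S\mathsf R)^j1
  \le C/\varepsilon$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}(b)]
  Let $\varepsilon=(n\tilde p-1)\wedge1$, so that $\varepsilon\ge C_1/n$ and
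  $1/\tilde p\le n/(1+\varepsilon)$. Fix $J\ge1$, and write $\gamma^J$ for
  the set of sites in the first $J$ blocks of a path $\gamma$. With $\Gamma$
  independent of $\cO$, define
  \begin{equation}
    Y_J\coloneqq E\Big[\frac{\one_{\{\Gamma^J\subset\cO\}}}{f(\Gamma^J)}
    \,\Big|\,\cO\Big].
  \end{equation}
  Then $E[Y_J]=1$. Moreover, $E[Y_J^2]$ is the average of
  $f(K\cup K')/(f(K)f(K'))$, where $K=\gamma^J$, $K'=\Gamma^J$, and
  $\gamma$, $\Gamma$ are independent copies of the path.

  Let $D=K'\setminus K$. Comparing heights, we see that
  $D\cap\gamma=\emptyset$. By Assumption~\ref{ass}(b) and
  Lemma~\ref{lem:thin}(b),
  \begin{equation}
    \label{eqn:union}
    f(K\cup K')\le f(K)f(D)\prod_{y\in D}e^{aU(y)}
    \le f(K)f(D)\prod_{y\in D}\big(1+V(y)\big),
  \end{equation}
  where we used that $aU(y)\le1$ on $D$. On the other hand,
  Assumption~\ref{ass}(a) implies that for a finite set $L$ and $y\notin L$
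  we have $f(L\cup\{y\})\ge p\,f(L)$, and that
  $f(L\cup\{y\})\ge\tilde p\,f(L)$ if $L$ contains a neighbour of $y$. We add
  the sites of $K\cap K'$ to $D$ in the order in which $\Gamma$ visits them.
  For each of them, except for the origin, its predecessor on $\Gamma$ is
  already present. Hence
  \begin{equation}
    \label{eqn:single}
    f(K')\ge f(D)\,p\,\tilde p^{\,\abs{K\cap K'}-1}.
  \end{equation}
  Combining \eqref{eqn:union} and \eqref{eqn:single} gives
  \[
    \frac{f(K\cup K')}{f(K)f(K')}\le\frac1p\prod_{t\ge1}\big(1+V(\Gamma_t)\big).
  \]
  By Proposition~\ref{pro:functional}, $E[Y_J^2]\le C/(p\varepsilon)$, and so
  $P(Y_J>0)\ge cp\varepsilon$ for every $J$. On the event $\{Y_J>0\}$, the
  component of the origin in $\cO$ has at least $Jm$ sites. Letting
  $J\to\infty$ completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}
\label{sec:proof}

It remains to combine Theorem~\ref{thm:criterion} with the results of
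Section~\ref{sec:decomposition}. We start with the free field. For $h>0$ with
$\log n\le h^2\le\frac52\log n$, set
\begin{equation}
  \mu(h)\coloneqq n\,P(\varphi(0)\ge h)\,e^{h^2/n}.
\end{equation}
By Proposition~\ref{pro:gff} and Theorem~\ref{thm:criterion}, there is a
constant $C$ such that $E^{\ge h}$ percolates if $\mu(h)\ge1+C/n$, and does
not percolate if $\mu(h)\le1-C/n$. The function $\mu$ is continuous, and by
\eqref{eqn:hazard} we have $(\log\mu)'(h)\le-h/g(0)+2h/n<0$. By the Gaussian
tail estimates, it is larger than $2$ at the left end of the interval and
smaller than $1/2$ at the right end. Since $E^{\ge h}$ decreases in $h$, the
critical level $h_\star$ lies in this interval and
$\mu(h_\star)=1+O(1/n)$. That is,
\begin{equation}
  \label{eqn:implicit}
  \pG=\frac1n\Big(1-\frac{h_\star^2}n+O\Big(\frac1n\Big)\Big).
\end{equation}
In particular, $\bar\Phi(h_\star/\sqrt{g(0)})=(1+o(1))/n$. Using
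$\bar\Phi(t)\sim e^{-t^2/2}/(t\sqrt{2\pi})$ and \eqref{eqn:gone}, we obtain
$h_\star^2=2\log n-\log(4\pi\log n)+o(1)$. Inserting this into
\eqref{eqn:implicit} proves \eqref{eqn:mainG}.

For random interlacements we argue in the same way, with
Proposition~\ref{pro:ri} and the function $u\mapsto ne^{-u/g(0)+2u/n}$ on
$[\frac12\log n,\frac54\log n]$. It follows that $u_\star$ lies in this
interval and that $n\,\pR\,e^{2u_\star/n}=1+O(1/n)$. By \eqref{eqn:gone},
this reads $u_\star(1-3/n)=\log n+O(1/n)$. This gives the second formula in
\eqref{eqn:levels}, and then \eqref{eqn:mainR}.

The last claim of the theorem follows from \eqref{eqn:mainG},
\eqref{eqn:mainR}, and the bound $\pS\ge1/(2d-1)$ obtained by counting
self-avoiding paths. \qed

\begin{remark}
  We end with some comments on the scope of the argument. Bernoulli site
  percolation satisfies Assumption~\ref{ass} with $a=0$ and $\tilde p=p$. For
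  this model Theorem~\ref{thm:criterion} recovers
  $\pS=\frac1{2d}+O(d^{-2})$, and \eqref{eqn:bernoulli} shows that a term of
  order $1/d$ cannot be avoided in part (b) of the theorem. Identifying the
  coefficient of $d^{-2}$ in Theorem~\ref{thm:main} would require taking the
  squares of the lattice into account exactly, which we have not done.

  The dimension from which the inequality $\pG<\pS$ follows from our proof is
  very large, since $\log d$ has to exceed a multiple of $C_1$. Low
  dimensions seem to need a different method. For $d=3$, for instance, the
  potential $U$ of an infinite path is infinite, and the second moment
  computation of Section~\ref{sec:supercritical} does not apply.
\end{remark}

\frenchspacing
\end{document}
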